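# Zero Knowledge from No-Signaling Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multi-prover interactive proofs base zero knowledge on a physical assumption, namely that the provers cannot communicate. Known constructions for NP assume more. They are proved sound against classical or entangled provers, and for several of them the zero knowledge simulator is itself an attack that uses no communication.

We show that the inability to communicate is enough. Every language in EXP has a one-round statistical zero knowledge multi-prover proof that is sound against *all no-signaling provers*, with exponentially small errors. Even without zero knowledge, no language outside EXP has such a proof. For NP the honest provers are efficient given a witness. The main tool is a commitment scheme whose extractor is a classical process without causal order. This extractor assigns valid probabilities to every no-signaling strategy, although no verifier can run it.

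If a malicious verifier must ask its questions simultaneously, as in relativistic implementations, then three provers suffice for NP, whereas two capture only languages in SZK. We also show that perfect zero knowledge with strict polynomial-time simulation is confined to $\mathsf{C_=P}$.

**Keywords:** zero knowledge; multi-prover interactive proofs; no-signaling strategies; commitments; indefinite causal order

## 1 Introduction

Statistical zero knowledge with a single prover is impossible for NP unless the polynomial hierarchy collapses [For87, AH91, BHZ87]. Ben-Or, Goldwasser, Kilian, and Wigderson [BGKW88] avoided this limitation by using several provers and keeping them apart. Their *multi-prover interactive proofs* (MIPs) rest on an assumption that physics can enforce: provers who are questioned at spacelike separation cannot communicate.

The original soundness proofs also assume that the provers are classical, and entanglement can break protocols of this kind [CSST11]. Chiesa, Forbes, and Spooner [CFS17] developed algebraic commitments and a zero knowledge sumcheck protocol. Together with Gur [CFGS18], they used these tools to show that spatial isolation yields zero knowledge against entangled provers too.

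This still assumes that the provers obey quantum mechanics. Isolation itself guarantees only that their strategy is *no-signaling*: the answers of any set of provers have a distribution that does not depend on the questions asked of the others. We ask:

> *Does the inability to communicate, with no further assumption, imply zero knowledge?*

### 1.1 Prior techniques for achieving zero knowledge

Zero knowledge is well understood for classical provers [BGKW88, DFKNS92], for entangled provers [CL17, CFGS18, GSY19, MS24], and for probabilistically checkable proofs [GOS25]. Separately, Kalai, Raz, and Rothblum [KRR14] proved that MIPs with no-signaling soundness capture exactly EXP. To our knowledge, no protocol for an NP-complete language was known to have both properties. Crépeau, Massenet, Salvail, Stinchcombe, and Yang [CMSSY20, Section 6] ask for one.

The two properties pull in opposite directions. Crépeau and Yang [CY19] observe that the simulators of standard protocols can be implemented by no-signaling parties, so that cheating provers can simply run them.

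Commitments face a similar obstacle. Fehr and Fillinger [FF15] show that every single-round two-prover commitment that is almost perfectly hiding is broken by no-signaling provers. They also give a three-prover scheme in which the probabilities of opening to $0$ and to $1$ sum to about $1$. That guarantee concerns a single commitment. It does not provide a joint distribution for many committed values that is independent of which ones get opened, and this is what a soundness proof needs.

### 1.2 Main result: zero knowledge for everything provable

We consider one-round protocols in which the honest verifier fixes all its questions in advance, so that they can be asked at spacelike separation. The honest provers are classical. A malicious verifier is computationally unbounded and *adaptive*: it may question the provers in any order, using earlier answers to choose later questions.

**Theorem 1.1** (informal version of Corollary 7.4). *Every language in* EXP *has a one-round MIP that is sound against no-signaling provers and statistical zero knowledge against adaptive verifiers, with exponentially small errors. For languages in* NP*, the honest provers run in polynomial time given a witness.*

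Requiring zero knowledge therefore does not shrink the class of languages with no-signaling MIPs. The theorem follows from a general transformation (Theorem 7.1) that adds zero knowledge to any one-round no-signaling MIP with perfect completeness.

The transformation preserves efficiency. A time-$T$ computation, with $T\le 2^{\mathrm{poly}(n)}$, can be delegated with provers that run in time $\mathrm{poly}(T)$ and a verifier and simulator that run in time $\mathrm{poly}(n)$. This covers sumcheck claims about arithmetic circuits and polynomial-space computations, two central examples in [CFS17].

### 1.3 Further results: the number of provers, and limitations

In a relativistic implementation, the timing that isolates the provers also prevents the verifier from carrying one prover's answer to another. For such *simultaneous* verifiers we determine how many provers are needed.

**Theorem 1.2** (informal version of Theorems 8.1 and 9.1(1)). NP *has three-prover one-round MIPs with no-signaling soundness error close to $1/2$ that are statistical zero knowledge against simultaneous verifiers. Every language with a two-prover protocol of this kind is in* SZK*.*

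The zero knowledge of [CFS17] is perfect, and ours is statistical. We give evidence that this is unavoidable.

**Theorem 1.3** (informal version of Theorem 9.1(2,3)). *Consider one-round MIPs with no-signaling soundness and strict polynomial-time simulators. Perfect zero knowledge is possible only for languages in $\mathsf{C_=P}$. Statistical zero knowledge with soundness that tolerates an inverse-polynomial amount of signaling is possible only for languages in* coAM*.*

In particular, perfect and statistical zero knowledge differ in this model unless $\mathsf{EXP}=\mathsf{C_=P}$, which would imply $\mathsf{EXP}=\mathsf{PSPACE}$.

Two questions remain open. We do not know whether a constant number of provers suffices for NP against adaptive verifiers; our protocol needs $\omega(\log n)$ provers for negligible error. We also do not know whether all of $\mathsf{C_=P}$ has perfect zero knowledge protocols.

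## 2 Techniques

### 2.1 The simulator is almost an attack

On a true statement, a simulator is statistically close to a no-signaling strategy, since the honest provers do not signal. Suppose that the language is hard. Then we should expect false statements on which the simulator convinces the verifier and shows no signaling that an efficient experiment can detect.

A soundness proof must therefore depend on events that a malicious verifier almost never reaches. We look for a way to *extract* committed values from any no-signaling strategy that defines a probability distribution, but does not correspond to any interaction with the provers.

### 2.2 Extraction without causal order

Consider three provers, indexed modulo $3$. Prover $i$ receives a bit $q_i$ and returns a bit $b_i$. Imagine questioning them according to the rule

$$q_i=b_{i+1}(1-b_{i+2}).$$

Each question depends on the other two answers, so no prover can be questioned first. Nevertheless, for every no-signaling strategy, the probabilities of the transcripts obeying this rule sum to exactly $1$. The rule is the *Lugano process* of Araújo, Feix, Baumeler, and Wolf [BW16], a basic example in the study of indefinite causal order. Its normalization is known; see also [LSK+26] for its relation to the no-signaling conditions. Our contribution is to use it as an extractor.

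The honest provers choose a random non-constant string $b$. They attach to their answers random values that add up to a secret only when the questions obey the rule. The extractor always obtains the secret. A real verifier has to ask its first question blindly, and gets it wrong with probability at least $1/3$.

We distribute Shamir shares of a message among many independent triples, and call the result an *envelope*. The verifier obtains too few shares to learn anything, while the extractor obtains all of them.

In spirit this resembles the statistically hiding commitments of Kalai, Khurana, and Sahai [KKS18], which are extractable with exponentially small probability. Their extraction is exploited by assuming subexponential hardness. Ours is unconditional, because the normalization is exact.

### 2.3 From envelopes to zero knowledge

Given a no-signaling MIP, each prover masks its answer with a pairwise independent function of its question; compare [DFKNS92]. The masks are stored in envelopes. One more prover learns the verifier's coins and shows that the masked answers would be accepted, using the three-party form of "MPC in the head" [IKOS07, GMO16]. A last prover opens some of the envelopes.

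Extraction preserves the no-signaling conditions exactly. Removing the extracted masks therefore gives a no-signaling strategy for the original MIP, whose soundness we use as a black box.

### 2.4 Three provers

Against simultaneous verifiers, an ordinary adaptive experiment can serve as the extractor. One prover announces a random key. Two provers together disclose the envelopes only if their questions differ by that key, which is a conditional disclosure of secrets [GIKM00]. The extractor can use the key, but a simultaneous verifier receives it too late.

## 3 Roadmap

Section 4 gives definitions. Section 5 defines the extractor, and Section 6 constructs envelopes. Section 7 proves Theorem 1.1, first with ideal envelopes and then with real ones. Section 8 gives the three-prover protocol, and Section 9 proves the limitations.

## 4 Preliminaries

**Conventions.** Indices in $\mathbb Z_3$ are taken modulo $3$, and all fields have characteristic $2$. Algorithms may draw uniform bits and uniform elements of $\mathbb Z_3$. Distances between distributions are statistical distances.

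**Strategies.** A *strategy* for $k$ provers assigns a distribution $P(a\mid q)$ on answer tuples to every question tuple $q$, including tuples that the honest verifier never asks. It is *no-signaling* if, for every $T\subseteq[k]$, the distribution of $a_T$ depends only on $q_T$. We then write this marginal as $P(a_T\mid q_T)$. It is *$\delta$-no-signaling* if the distributions of $a_T$ under $q$ and $q'$ are within distance $\delta$ whenever $q_T=q'_T$.

**Definition 4.1.** A *no-signaling MIP* for a language $L$, with soundness error $s$, consists of provers $P_1,\dots,P_k$ and a polynomial-time verifier $V$. On input $x$, the verifier draws coins $r$, sends $q_j(r)$ to $P_j$, receives one answer from each prover, and accepts or rejects. The honest provers share a random string and possibly a witness, and each computes its answer from these, $x$, and its own question.

- *Completeness.* If $x\in L$, then $V$ accepts the honest provers with probability $1$.
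- *Soundness.* If $x\notin L$, then $V$ accepts every no-signaling strategy with probability at most $s$.

A malicious verifier is computationally unbounded and asks each prover at most one question. Malformed questions are replaced by a default. An *adaptive* verifier chooses each next prover and question after seeing the earlier answers. A *simultaneous* verifier chooses all its questions at the start.

**Definition 4.2.** An MIP is *zero knowledge with error $\varepsilon$* against a class of verifiers if there is a strict polynomial-time simulator with the following property. The simulator receives $x$ and answers questions in place of the provers, keeping state and never rewinding. For every $x\in L$, every valid witness, and every verifier in the class, the real and simulated views are within distance $\varepsilon$. Zero knowledge is *statistical* if $\varepsilon$ is negligible and *perfect* if $\varepsilon=0$.

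**Theorem 4.3** ([KRR14]; converse from [DLNNR04]). *Every language in $\mathsf{DTIME}(T)$, with $n\le T\le2^{\mathrm{poly}(n)}$, has a no-signaling MIP with soundness error $2^{-n}$ whose honest provers run in time $\mathrm{poly}(T)$. Conversely, every language with a no-signaling MIP of soundness error at most $1/2$ is in* EXP*.*

## 5 Extraction without causal order

Define $\omega:\{0,1\}^3\to\{0,1\}^3$ by

$$\omega_i(b):=b_{i+1}(1-b_{i+2}),\qquad i\in\mathbb Z_3 .$$

The two constant strings are mapped to $000$. A non-constant string has exactly one index $i$ with $(b_{i+1},b_{i+2})=(1,0)$, and it is mapped to the unit vector $\mathbf 1_i$. Each unit vector has two preimages.

A *triple* consists of three provers, indexed by $\mathbb Z_3$, whose questions are single bits and whose answers begin with a bit $b_i$. If $a$ lists the three answers, we write $\omega(a)$ for $\omega(b_0,b_1,b_2)$.

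**Lemma 5.1.** *Let $P$ be a no-signaling strategy for a triple and some further provers. For all questions $q'$ and answers $a'$ of the further provers,*

$$\sum_a P(a,a'\mid\omega(a),q')=P(a'\mid q').$$

*Proof.* Grouping the terms by the value of $\omega(a)$, the left side equals

$$P(b\text{ constant},\,a'\mid000,q')+\sum_{i\in\mathbb Z_3}P(b_{i+1}=1,\,b_{i+2}=0,\,a'\mid\mathbf 1_i,q').$$

The event in the $i$-th summand does not involve the answer of prover $i$. By no-signaling we may change that prover's question, replacing $\mathbf 1_i$ by $000$. The four conditions on $b$ partition $\{0,1\}^3$, so the sum is $P(a'\mid000,q')=P(a'\mid q')$. ∎

Now suppose that the provers consist of a set $\mathcal G$ of disjoint triples and a set $O$ of *outer* provers. For $G\subseteq\mathcal G$, write $\omega(a_G)$ for the result of applying $\omega$ to each triple in $G$.

**Definition 5.2.** The *extraction* of a no-signaling strategy $P$ is

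$$\widehat P(a_{\mathcal G},a_O\mid q_O):=P(a_{\mathcal G},a_O\mid\omega(a_{\mathcal G}),q_O).$$

**Corollary 5.3.** *For every $q_O$, the function $\widehat P(\cdot\mid q_O)$ is a probability distribution. For all $G\subseteq\mathcal G$ and $T\subseteq O$, its marginal on $(a_G,a_T)$ is*

$$P(a_G,a_T\mid\omega(a_G),q_T).$$

*In particular, this marginal does not depend on the questions to outer provers outside $T$.*

*Proof.* Marginals of no-signaling strategies are no-signaling. Sum out the triples outside $G$ one at a time using Lemma 5.1, and then sum out the outer provers outside $T$. Taking $G=T=\varnothing$ shows that the total mass is $1$. ∎

## 6 Envelopes

Fix a positive integer $\ell$, a field $\mathbb K$ with more than $10\ell$ elements, and distinct nonzero points $\gamma_1,\dots,\gamma_{10\ell}\in\mathbb K$.

An *opening* $\sigma$ specifies, for each $g\in[10\ell]$, a non-constant string $b^g\in\{0,1\}^3$ and a table $y^g:\mathbb Z_3\times\{0,1\}\to\mathbb K$. Its $g$-th *share* is

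$$s_g(\sigma):=\sum_{i\in\mathbb Z_3}y^g\big(i,\omega_i(b^g)\big).$$

The opening is *valid with content* $X\in\mathbb K$ if some polynomial $f$ of degree at most $8\ell$ satisfies $f(0)=X$ and $f(\gamma_g)=s_g(\sigma)$ for all $g$. For fixed $X$ and fixed strings $b^g$, the valid tables form an affine space.

**Construction 6.1.** An *envelope* consists of $10\ell$ triples. A protocol may use $N$ envelopes and any number of outer provers. One outer prover is the *opener*, and its question determines a set $I\subseteq[N]$.

1. *Sealing.* For each envelope $\nu$, with content $X_\nu$, the provers independently sample an opening $\sigma_\nu$ from their shared randomness. The strings $b^g$ are independent and uniform among the non-constant strings. The tables are uniform subject to validity with content $X_\nu$. Outer provers other than the opener do not use this randomness.
2. *Answers.* On question $c$, prover $i$ of triple $g$ returns $(b^g_i,\,y^g(i,c))$. The opener returns $(\sigma_\nu)_{\nu\in I}$.
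3. *Opening test.* The verifier sends each triple a uniformly random unit vector, independently of all other questions. For each $\nu\in I$, it checks that $\sigma_\nu$ is valid and that every prover of envelope $\nu$ gave the answer that $\sigma_\nu$ prescribes.

Honest provers always pass the opening test.

For the analysis, we define the *decoded content* $\widehat X_\nu$ from the answers of the provers of envelope $\nu$. Add the three field elements returned by each triple, obtaining a word of length $10\ell$. If this word differs in fewer than $\ell$ positions from the evaluations of a polynomial $f$ of degree at most $8\ell$, set $\widehat X_\nu:=f(0)$. Otherwise set $\widehat X_\nu:=0$. Two such polynomials would agree at more than $8\ell$ points, so $f$ is unique.

### 6.1 Binding

**Lemma 6.2.** *Let $P$ be no-signaling. Fix outer questions $q_O$, and let $\Phi$ be any condition on the outer answers. Let $\mathsf{Match}$ be the event that, for every $\nu\in I$, the opener's $\sigma_\nu$ is valid with content $\widehat X_\nu$. Then*

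$$\Pr_P[\Phi\text{ and the opening test passes}]\le\Pr_{\widehat P}[\Phi\text{ and }\mathsf{Match}]+(2/3)^\ell .$$

*Proof.* Fix outer answers $a_O$ that satisfy $\Phi$ and contain valid openings. Call a triple *opened* if it belongs to an envelope in $I$. For an opened triple $g$, let $a^*_g$ be the answers that the opening prescribes on the questions $\omega(b^g)$. The first bits of $a^*_g$ form $b^g$, so $\omega(a^*_g)=\omega(b^g)$.

Let $G$ be the set of opened triples to which the verifier happens to send $\omega(b^g)$. For our fixed $a_O$, a random choice of questions puts each opened triple in $G$ independently with probability $1/3$. Passing the test requires $a_G=a^*_G$. By no-signaling and then Corollary 5.3,

$$\Pr_P[a_O\text{ and the test passes}]\le\mathbb E_G\,P(a^*_G,a_O\mid\omega(a^*_G),q_O)=\mathbb E_G\Pr_{\widehat P}[a_O\text{ and }a_G=a^*_G].$$

Let $\Delta$ be the number of opened triples with $a_g\ne a^*_g$. The event $a_G=a_G^*$ says that $G$ avoids these triples. Exchanging the expectations, the right side equals

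$$\mathbb E_{\widehat P}\big[\mathbf 1[a_O]\cdot(2/3)^\Delta\big].$$

A triple with $a_g=a^*_g$ contributes the share $s_g(\sigma_\nu)$ to the decoder. Hence $\Delta<\ell$ implies $\mathsf{Match}$, and so $(2/3)^\Delta\le\mathbf 1[\mathsf{Match}]+(2/3)^\ell$. Summing over $a_O$ proves the lemma. ∎

### 6.2 Hiding

**Lemma 6.3.** *There is a polynomial-time algorithm that answers questions to the triples and the opener, and that learns only $(X_\nu)_{\nu\in I}$, at the moment the opener is questioned. For all contents, replacing the triples and the opener by this algorithm changes the view of any adaptive verifier by at most $N2^{-\ell/2}$.*

*Proof.* Say that triple $g$ is *hit* if, before its envelope is opened, all three of its provers are questioned and their questions form $\omega(b^g)$. Let $\mathsf{Bad}$ be the event that some envelope has more than $8\ell$ hit triples. The algorithm is as follows.

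> 1. Sample all strings $b^g$ honestly.
> 2. While an envelope is unopened, answer a question to prover $i$ of its triple $g$ with $b^g_i$ and a fresh uniform element of $\mathbb K$. Record this element as the corresponding table entry.
> 3. When envelope $\nu$ is opened, sample its tables uniformly, subject to the recorded entries and to validity with content $X_\nu$. Use these tables from then on.
> 4. If $\mathsf{Bad}$ occurs, abort.

Step 3 is linear algebra over $\mathbb K$.

Fix the contents, the strings $b^g$, and the randomness of the verifier and of the other outer provers. We claim that, as long as an envelope has at most $8\ell$ hit triples, every assignment to its queried entries extends to valid tables with content $X_\nu$.

Indeed, the assignment determines the shares of the hit triples. Some polynomial $f$ of degree at most $8\ell$ takes these values and has $f(0)=X_\nu$. Every other triple has an unqueried entry $y^g(i,\omega_i(b^g))$, which we can set so that its share equals $f(\gamma_g)$.

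Thus the affine space of valid tables projects onto the queried entries. In the real execution, until $\mathsf{Bad}$ occurs, each newly queried entry of an unopened envelope is therefore uniform given the past. At opening time, the tables are uniform among the valid ones consistent with the past. So the real and simulated executions can be coupled to agree until $\mathsf{Bad}$ occurs.

It remains to bound the probability of $\mathsf{Bad}$ in the simulation. Consider the first question to a triple $g$ of an unopened envelope, say the bit $c$ sent to prover $i$. Nothing earlier depends on $b^g$, and $\omega(b^g)$ is a uniform unit vector. Hence, conditioned on the past, $c=\omega_i(b^g)$ with probability at most $2/3$. This equality is necessary for a hit.

The number of hits in an envelope is therefore dominated by a binomial variable with parameters $10\ell$ and $2/3$. By Hoeffding's inequality, it exceeds $8\ell$ with probability at most

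$$\exp\big(-2\cdot10\ell\cdot(2/15)^2\big)=e^{-16\ell/45}\le2^{-\ell/2}.$$

A union bound over the envelopes completes the proof. ∎

## 7 Zero knowledge for exponential time

**Theorem 7.1.** *Suppose that $L$ has a $k$-prover no-signaling MIP with soundness error $s$ and verifier time $t_V$. For all polynomially bounded, efficiently computable $\lambda,\ell\ge1$, the language $L$ has a no-signaling MIP that is zero knowledge against adaptive verifiers, with the following parameters.*

| Parameter | Value |
|---|---|
| number of provers | $k+2+90\lambda\ell$ |
| soundness error | $s+(2/3)^\lambda+(2/3)^\ell$ |
| zero knowledge error | $3\lambda\,2^{-\ell/2}$ |
| verifier and simulator time | $\mathrm{poly}(t_V,\lambda,\ell)$ |
| prover time | total time of the original provers, plus $\mathrm{poly}(t_V,\lambda,\ell)$ |

The proof has two steps. Section 7.1 gives a protocol with *ideal envelopes*, in which there are no triples and the opener returns the requested contents directly. Section 7.2 replaces these with Construction 6.1.

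### 7.1 Step 1: ideal envelopes

Let $(P_1,\dots,P_k,V)$ be the given MIP. Encode its questions and answers as elements of a field $\mathbb F$. Write $P_j(q)$ for the honest answer to $q$, which also depends on the shared randomness and witness. For questions that $V$ never asks, define it arbitrarily.

A *mask* is a vector $u=(\alpha_j,\beta_j)_{j\in[k]}\in\mathbb F^{2k}$, viewed as a bit string. Given $x$, coins $r$, and $c'\in\mathbb F^k$, consider a Boolean circuit that takes $u$ as input and decides whether $V$, with coins $r$, accepts the answers

$$\big(c'_j+\alpha_jq_j(r)+\beta_j\big)_{j\in[k]}.$$

Introducing one variable per gate gives a system $Q(u,v)=0$ of quadratic equations over $\mathbb F_2$. It has a solution $v$ exactly when the circuit accepts $u$, and a solution is then easy to compute. We pad the system so that its dimensions do not depend on $r$ or $c'$.

For $i\in\mathbb Z_3$, let $z_i=(u_i,v_i)$ be a block of variables, and let $d$ be a fixed string of the same length as $v$. A quadratic monomial involves at most two of the three blocks. By expanding and assigning each monomial to a pair of blocks that contains it, we obtain

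$$Q(u_0+u_1+u_2,\;d+v_0+v_1+v_2)=\sum_{i\in\mathbb Z_3}Q_i(z_i,z_{i+1}).\tag{7.1}$$

The maps $Q_i$ are efficiently computable from $(x,r,c',d)$.

**Construction 7.2.** The provers are $D_1,\dots,D_k$, $B$, and the opener $A$. They run $\lambda$ copies of the following. All copies use the same coins $r$, the same questions to the $D_j$, and the same randomness for the original provers. The contents and challenges are independent across copies.

1. The provers share three uniformly random contents $X_i=(u_i,v_i,\rho_i)$, for $i\in\mathbb Z_3$. Here $\rho_i$ has one bit for each equation of $Q$. The mask is $u=(\alpha_j,\beta_j)_j:=u_0+u_1+u_2$.
2. The verifier draws $r$ and a uniform challenge $e\in\mathbb Z_3$. It sends $q_j(r)$ to $D_j$, sends $r$ to $B$, and sends $e$ to $A$.
3. On question $q_j$, prover $D_j$ returns $c_j:=P_j(q_j)+\alpha_jq_j+\beta_j$.
4. On question $r$, prover $B$ sets $c'_j:=P_j(q_j(r))+\alpha_jq_j(r)+\beta_j$ for all $j$. It computes $v$ with $Q(u,v)=0$, and returns $c'$ together with
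$$d:=v+v_0+v_1+v_2,\qquad o_i:=Q_i(z_i,z_{i+1})+\rho_i+\rho_{i+1}\quad(i\in\mathbb Z_3).$$
5. On question $e$, prover $A$ returns $X_e$ and $X_{e+1}$.
6. The verifier accepts if every copy passes three checks:
   - **(C1)** $c=c'$;
   - **(C2)** $o_0+o_1+o_2=0$;
   - **(C3)** $o_e=Q_e(z_e,z_{e+1})+\rho_e+\rho_{e+1}$.

Given $r$, arbitrary contents, and arbitrary answers of the $D_j$, call a copy *false* if $V$ rejects the unmasked answers $(c_j+\alpha_jq_j(r)+\beta_j)_j$.

**Lemma 7.3.** *Construction 7.2 has the following properties.*

- *Completeness. For $x\in L$, the honest provers always pass.*
- *Soundness. Fix $r$, all contents, and the answers of the $D_j$ and $B$. If $t$ copies are false, then the checks hold with these contents for at most a $(2/3)^t$ fraction of the challenge vectors.*
- *Zero knowledge. With ideal envelopes, the protocol is perfect zero knowledge against adaptive verifiers.*

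*Proof.* **Completeness.** The original MIP has perfect completeness, so the solution $v$ exists for every $r$. Checks (C1) and (C3) hold by definition. Check (C2) follows from (7.1), because each $\rho_i$ appears twice in the sum.

**Soundness.** Suppose that a copy satisfies (C1) and (C2), and satisfies (C3) for all three values of $e$. Summing (C3) over $e$ and using (7.1) gives $Q(u,d+v_0+v_1+v_2)=0$. Since $c=c'$, the copy is not false. So a false copy passes for at most two of its three challenges, and the challenges of different copies are independent.

**Zero knowledge.** Fix the randomness of the original provers, and fix arbitrary questions $q_1,\dots,q_k,r,e$. These questions need not be consistent with each other. We claim that the answers in one copy are uniform subject to (C2), (C3), and

- **(C1′)** $c_j=c'_j$ for every $j$ with $q_j=q_j(r)$.

The opened contents $X_e$ and $X_{e+1}$ are uniform. Condition on them, and reveal the three parts of $X_{e+2}$ in turn.

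1. The part $u_{e+2}$ makes the mask uniform. By pairwise independence of affine functions, $(c,c')$ is uniform subject to (C1′).
2. The solution $v$ is now determined, and $v_{e+2}$ makes $d$ uniform.
3. The part $\rho_{e+2}$ makes $o_{e+1}$ uniform. Then (C3) determines $o_e$, and (C2) determines $o_{e+2}$.

This proves the claim. The resulting distribution does not depend on the original provers' randomness or witness, and the copies are independent.

Next, the answers of any subset of the provers are uniform subject to the constraints that involve only those provers. To see this, add one prover at a time and note that its number of valid answers does not depend on the answers already present:

- For $D_j$, the value $c_j$ is either free or fixed by (C1′).
- For $A$, everything is free, except that (C3) fixes $\rho_e$ if $B$ is present.
- For $B$, constraint (C1′) fixes some coordinates of $c'$, constraint (C3) fixes $o_e$ if $A$ is present, and (C2) fixes one more of the $o_i$. The rest is free.

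The simulator answers each question uniformly subject to the constraints that involve this prover and those already questioned. The list above shows how to do so efficiently.

An honest answer depends only on the shared randomness and that prover's question. Hence an adaptive transcript has the same probability as its answers would have if its questions had been fixed in advance. The simulation is therefore perfect. ∎

### 7.2 Step 2: real envelopes

*Proof of Theorem 7.1.* Seal the $N=3\lambda$ contents of Construction 7.2 using Construction 6.1, over a field $\mathbb K$ large enough to hold a content. Surplus bits are ignored. The outer provers are $D_1,\dots,D_k$, $B$, and $A$. The opener $A$ now returns openings. The verifier performs the opening test, and then performs (C1)–(C3) on the opened contents.

Each envelope uses $30\ell$ provers, which gives the stated count. Completeness and the running times follow from the constructions.

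**Zero knowledge.** Replace the triples and the opener by the algorithm of Lemma 6.3. This changes the view by at most $3\lambda2^{-\ell/2}$. That algorithm and the malicious verifier together form an adaptive verifier for the protocol with ideal envelopes. Lemma 7.3 simulates its view perfectly.

**Soundness.** Let $x\notin L$, and let $P$ be a no-signaling strategy with extraction $\widehat P$. Apply Lemma 6.2 for each choice of $r$ and of the challenges, taking $\Phi$ to be the checks (C1)–(C3). This gives

$$\Pr[\text{accept}]\le\Pr_{\widehat P}\big[\text{all copies pass (C1)–(C3) with the decoded contents}\big]+(2/3)^\ell .$$

The event on the right does not involve the answer of $A$. By Corollary 5.3, the joint distribution of $r$, the decoded contents, and the answers of the $D_j$ and $B$ is independent of the challenges. Let $t$ be the number of copies that are false with respect to the decoded contents. By Lemma 7.3, the probability on the right is at most $\mathbb E[(2/3)^t]$.

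Fix one copy. We define a strategy for the original MIP. On arbitrary questions $(q_1,\dots,q_k)$, sample the answers of the triples and of the $D_j$ from $\widehat P$. Decode this copy's mask $(\widehat\alpha_j,\widehat\beta_j)_j$, and output

$$a_j:=c_j+\widehat\alpha_jq_j+\widehat\beta_j\qquad(j\in[k]).$$

For $T\subseteq[k]$, the tuple $a_T$ is a function of $q_T$, the answers of the triples, and $c_T$. By Corollary 5.3, its distribution depends only on $q_T$. This strategy is therefore no-signaling, and $V$ accepts it with probability at most $s$.

So each copy is false with probability at least $1-s$, and $\mathbb E[1-t/\lambda]\le s$. By convexity,

$$(2/3)^t\le(1-t/\lambda)+(t/\lambda)(2/3)^\lambda\qquad\text{for }0\le t\le\lambda .$$

Taking expectations gives $\mathbb E[(2/3)^t]\le s+(2/3)^\lambda$, as required. ∎

**Corollary 7.4.** *A language has a no-signaling MIP with soundness error $2^{-\Omega(n)}$ and zero knowledge error $2^{-\Omega(n)}$ against adaptive verifiers if and only if it is in* EXP*. For languages in* NP*, the honest provers can run in polynomial time given a witness.*

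*Proof.* Apply Theorem 7.1 with $\lambda=\ell=n$ to Theorem 4.3, which also gives the converse. For NP, start instead from the one-prover protocol in which the prover sends the witness. This protocol has $s=0$. ∎

**Remark 7.5.** For NP, taking $\lambda=1$ gives $90\ell+3$ provers, soundness error $2/3+(2/3)^\ell$, and zero knowledge error $3\cdot2^{-\ell/2}$. Hence $\omega(\log n)$ provers suffice for statistical zero knowledge.

## 8 Three provers against simultaneous verifiers

**Theorem 8.1.** *For every $L\in\mathsf{NP}$ and every polynomial $\lambda$, there is a three-prover no-signaling MIP for $L$ with soundness error $\frac12+\frac12(2/3)^\lambda$ and zero knowledge error $2^{-\lambda}$ against simultaneous verifiers. The honest provers run in polynomial time given a witness.*

We use a simplified form of Construction 7.2. Let $Q(v)=0$ be a quadratic system that is satisfiable exactly when $x\in L$, with a solution computable from a witness. Delete the provers $D_j$, the coins $r$, the mask, the strings $c$ and $c'$, and check (C1). Prover $B$ now receives no question. Let $\mu$ denote its answer, which lists $(d,o_0,o_1,o_2)$ for each copy.

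Let $X_1,\dots,X_{3\lambda}$ be the contents, let $e\in\mathbb Z_3^\lambda$ be the challenge vector, and let $I(e)$ be the set of opened indices. The proof of Lemma 7.3 gives two facts.

- **(F1)** For $x\in L$, the pair $\big(\mu,(X_\nu)_{\nu\in I(e)}\big)$ can be simulated perfectly from $x$ and $e$.
- **(F2)** For $x\notin L$, any fixed $\mu$ and contents pass (C2) and (C3) for at most a $(2/3)^\lambda$ fraction of the vectors $e$.

**Construction 8.2.** Let $\mathbb K$ be a field with at least $2^\lambda$ elements that is large enough to hold a content. The provers share $\mu$, the contents, and independent uniform elements $\kappa,\alpha_\nu,\beta_\nu\in\mathbb K$ for $\nu\in[3\lambda]$. The verifier chooses $t_1,t_2\in\mathbb K$ and $e$ uniformly and independently.

1. On question $t_1$, prover $C_1$ returns $\kappa$, $\mu$, and the vector $(\alpha_\nu t_1+\beta_\nu)_\nu$.
2. On question $t_2$, prover $C_2$ returns the vector $(\alpha_\nu(t_2+\kappa)+\beta_\nu+X_\nu)_\nu$.
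3. On question $e$, prover $A$ returns $\kappa$ and $(\alpha_\nu,\beta_\nu,X_\nu)_{\nu\in I(e)}$.

The verifier accepts if two tests pass.

- $\mathsf T_1$: provers $C_1$ and $A$ report the same $\kappa$; the coordinates of $C_1$'s vector in $I(e)$ agree with $A$'s values; and $\mu$ and $A$'s contents pass (C2) and (C3).
- $\mathsf T_2$: the coordinates of $C_2$'s vector in $I(e)$ agree with $A$'s values, including $A$'s value of $\kappa$.

*Proof of Theorem 8.1.* Completeness is immediate.

**Zero knowledge.** The simulator obtains $\mu$ and the opened contents from (F1). It samples $\kappa$ and the opened pairs $(\alpha_\nu,\beta_\nu)$, and computes the opened coordinates honestly. It fills the other coordinates of both vectors with independent uniform elements.

If $t_1\ne t_2+\kappa$, then the two real coordinates at an unopened index are independent and uniform, whatever $X_\nu$ is. A simultaneous verifier chooses its questions independently of $\kappa$. So the simulation is exact outside an event of probability $1/|\mathbb K|\le2^{-\lambda}$.

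**Soundness.** Let $x\notin L$, and let a no-signaling strategy $P$ be accepted with probability $p$. Write $a_1,a_2,a_A$ for the three answers, and $\kappa(a_1),\kappa(a_A)$ for the reported keys. Define

$$H(t_1,e,a_1,a_2,a_A):=\frac{1}{|\mathbb K|\,3^\lambda}\,P\big(a_1,a_2,a_A\mid t_1,\;t_1+\kappa(a_1),\;e\big).$$

Summing over $a_2$ gives, by no-signaling, the real distribution of $(t_1,e,a_1,a_A)$. So $H$ is a probability distribution, and $\Pr_H[\mathsf T_1]\ge p$. Summing over $a_A$ instead shows that $(t_1,a_1,a_2)$ is independent of $e$ under $H$.

Under $H$, evaluate $\mathsf T_2$ at $t_2:=t_1+\kappa(a_1)$. When $\mathsf T_1$ holds, this equals $t_1+\kappa(a_A)$. Make this substitution, drop the remaining conditions of $\mathsf T_1$, and sum out $a_1$. We obtain

$$\Pr_H[\mathsf T_1\wedge\neg\mathsf T_2]\le\mathbb E_{t_1,e}\sum_{a_2,a_A}P\big(a_2,a_A\mid t_1+\kappa(a_A),e\big)\,\mathbf 1[\neg\mathsf T_2].$$

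For each fixed $a_A$, the element $t_1+\kappa(a_A)$ is uniform. The right side is therefore the real probability that $\mathsf T_2$ fails, which is at most $1-p$. Hence $\Pr_H[\mathsf T_1\wedge\mathsf T_2]\ge2p-1$.

Let $\widehat X_\nu$ be the sum of the $\nu$-th coordinates of the vectors in $a_1$ and $a_2$. When both tests hold, $t_2+\kappa=t_1$, so $\widehat X_\nu$ equals the opened content for every $\nu\in I(e)$. Then $\mu$ and the contents $\widehat X_\nu$ pass (C2) and (C3). They are independent of $e$, so (F2) gives $2p-1\le(2/3)^\lambda$. ∎

An adaptive verifier could carry out the experiment $H$ itself and read every content. This is why Section 7 needs an extractor that no verifier can run.

## 9 Limitations

The following bounds assume zero knowledge only against simultaneous verifiers, so they also apply to the adaptive notion. Recall that $L\in\mathsf{C_=P}$ if some GapP function vanishes exactly on $L$.

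**Theorem 9.1.** *Let $L$ have a no-signaling MIP with constant soundness error $s<1$ and negligible zero knowledge error $\varepsilon$ against simultaneous verifiers.*

1. *If there are two provers, then $L\in\mathsf{SZK}$.*
2. *If $\varepsilon=0$, then $L\in\mathsf{C_=P}$.*
3. *If the soundness bound holds against all $\delta$-no-signaling strategies, for some $\delta\ge1/\mathrm{poly}(n)$, then $L\in\mathsf{coAM}$.*

*Proof.* For every input $x$, let $S_x(a\mid q)$ be the distribution of the simulator's answers to $q$. After clocking the simulator and replacing malformed answers by a default, this is an efficiently samplable strategy. If $x\in L$, then for every $q$ it is within distance $\varepsilon$ of the honest strategy. In that case $S_x$ is $2\varepsilon$-no-signaling and is rejected with probability at most $\varepsilon$.

**(1)** We use a coupling argument, as in [Hol09, FF15]. Fix default questions $q_1^\circ,q_2^\circ$. Let $M_1(\cdot\mid q_1)$ be the first marginal of $S_x$ at $(q_1,q_2^\circ)$, and let $M_2(\cdot\mid q_2)$ be its second marginal at $(q_1^\circ,q_2)$. Let $\delta_i(q)$ be the distance between $M_i(\cdot\mid q_i)$ and the $i$-th marginal of $S_x(\cdot\mid q)$.

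Sample from $S_x(\cdot\mid q)$, and modify each answer by an optimal coupling so that the $i$-th marginal becomes $M_i(\cdot\mid q_i)$. The resulting strategy is no-signaling, and on questions $q$ it is within $\delta_1(q)+\delta_2(q)$ of $S_x$. Hence, for $x\notin L$,

$$\Pr[V\text{ rejects }S_x]+\mathbb E_r\,\delta_1(q(r))+\mathbb E_r\,\delta_2(q(r))\ge1-s .$$

For $x\in L$, each of the three terms is at most $2\varepsilon$.

Each term is the distance between two efficiently samplable distributions. For the first, compare the verifier's decision with the constant "accept". For the others, compare the two relevant answers, each accompanied by $q(r)$. Choose one of the three pairs at random and include its index in the output.

This gives two distributions whose distance is at most $2\varepsilon$ if $x\in L$, and at least $(1-s)/3$ otherwise. Distinguishing these cases is in SZK, by the polarization lemma for Statistical Difference and the closure of SZK under complement [SV03].

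**(2)** If $x\in L$, then $S_x$ equals the honest strategy, so it is no-signaling and is never rejected. If $x\notin L$, soundness forbids it from having both properties. Thus $x\in L$ if and only if

$$\Pr[V\text{ rejects }S_x]+\sum_{T}\ \sum_{q,q':\,q_T=q'_T}\ \sum_{a_T}\big(S_x(a_T\mid q)-S_x(a_T\mid q')\big)^2=0 .$$

Each probability here is a $\#\mathsf P$ function divided by a common denominator $6^{\mathrm{poly}(n)}$. The class GapP is closed under differences, products, and exponential sums [FFK94]. After clearing denominators, the left side is therefore a GapP function.

**(3)** If $x\notin L$, then either $S_x$ is rejected with probability at least $1-s$, or there are $T,q,q'$ with $q_T=q'_T$ for which the two distributions of $a_T$ are more than $\delta$ apart. If $x\in L$, the rejection probability is at most $\varepsilon$, and all such distances are at most $2\varepsilon$.

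To decide whether $x\notin L$, Arthur tests the first alternative by sampling. For the second, Merlin sends $(T,q,q')$. Arthur draws polynomially many independent samples, each from one of the two distributions chosen by a private coin. He accepts if Merlin identifies at least a $1/2+\delta/4$ fraction of the coins. This is a constant-round interactive proof for the complement of $L$, which is therefore in AM [GS86, BM88]. ∎
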